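# Nearly Optimal Acceleration for Log-Optimal Portfolios, Poisson Likelihood and D-Optimal Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Log-optimal investment, Poisson likelihood maximization, proportionally fair allocation, D-optimal design and the minimum-volume enclosing ellipsoid all reduce to maximizing a log-determinant over the simplex. The objective has unbounded curvature. The best known first-order methods whose guarantees are free of condition numbers need $\tilde O(1/\varepsilon)$ passes over the data, and it has remained open whether they can be accelerated. We give a deterministic method that returns a primal-dual pair with gap $\varepsilon$ after $\tilde O(1/\sqrt\varepsilon)$ passes. The hidden factor is polylogarithmic in the dimensions and in $1/\varepsilon$, and does not depend on the entries of the data. The method combines a descent lemma in the local Hessian norm with a linearly convergent Frank-Wolfe routine that adjusts the proximal metric at every step. We also prove that every deterministic method that accesses the data through matrix-vector products needs $\Omega(1/\sqrt\varepsilon)$ of them.

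## 1 Introduction

Many estimation and allocation problems maximize the logarithm of a quantity that is linear in a vector of nonnegative weights. Examples are the growth rate of a portfolio [7], the likelihood in emission tomography [21], and the determinant of an information matrix [23]. Instances are often too large for Newton steps, so the methods of choice only multiply by the data and its transpose.

Let $A_1,\dots,A_n$ be nonzero positive semidefinite $d\times d$ matrices with a positive definite sum. Throughout, $\operatorname{tr}$ is the *normalized* trace, so $\operatorname{tr}I=1$, and $\langle X,Y\rangle=\operatorname{tr}(XY)$. Put $\mathcal Ax=\sum_jx_jA_j$ and $\mathcal A^*Y=(\langle A_j,Y\rangle)_{j\le n}$. We study the problem
$$\min_{x\in\Delta_n}\ f(x):=-\operatorname{tr}\ln\mathcal Ax=-\tfrac1d\ln\det\mathcal Ax \tag{P}$$
over the unit simplex $\Delta_n$, together with its dual
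$$\max\{\operatorname{tr}\ln Y:\ Y\succ0,\ \langle A_j,Y\rangle\le1\text{ for all }j\}. \tag{D}$$
For a feasible pair, the merit function
$$\mathsf{Gap}(x,Y):=f(x)-\operatorname{tr}\ln Y\ \ge\ 1-\langle Y,\mathcal Ax\rangle\ \ge\ 0$$
bounds the error in both problems. We measure complexity in *products*, that is, evaluations of $\mathcal A$ or $\mathcal A^*$.

**Acceleration for ill-conditioned functions.** The classical multiplicative algorithm solves (P) with $O(\varepsilon^{-1}\ln n)$ products on every instance [6, 26]. For smooth convex functions, Nesterov's method reduces $1/\varepsilon$ to $1/\sqrt\varepsilon$. We ask whether the same gain is possible for (P) without any constant that depends on the instance. A small example shows the difficulty.

**Example 1.1.** Let $f(x)=-\frac12(\ln x_1+\ln x_2)$. The analysis of accelerated Bregman methods requires
$$D_f\big((1-\tau)x+\tau z',\,(1-\tau)x+\tau z\big)\le C\tau^2D_\omega(z',z),$$
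where $D_f$ and $D_\omega$ are the Bregman divergences of $f$ and of a kernel $\omega$. Take $x=(\tau/4,1-\tau/4)$, $z=(1/4,3/4)$ and $z'=(1/2,1/2)$. The first coordinates of the two arguments on the left have ratio at least $3/2$, so the left side exceeds $0.04$. The right side tends to zero with $\tau$. Hence no fixed kernel works. ◆

### 1.1 Related literature

Closely related is the work of Dvurechensky, Safin, Shtern and Staudigl [10]. They showed that Frank-Wolfe methods need no global curvature constant on generalized self-concordant functions [24]. It is enough to bound the curvature along the current search direction in the local Hessian norm. They obtain $O(1/\varepsilon)$ bounds, and linear rates with instance-dependent constants, but do not study acceleration. Local curvature bounds also appear in the outer step of our method and again in its Frank-Wolfe subroutine.

**Methods with rate $1/\varepsilon$.** Multiplicative algorithms for (P) go back to [7, 21, 23]. The $O(\varepsilon^{-1}\ln n)$ bound is proved for D-optimal design by Cohen, Cousins, Lee and Yang [6], and for a class containing (P) by Zhao [26]. Frank-Wolfe methods need on the order of $d/\varepsilon$ rank-one steps [14, 27]. For (D) with diagonal data, the accelerated method of Criado, Martínez-Rubio and Pokutta [8] needs $\tilde O(1/\varepsilon)$ products in our normalization.

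Away steps converge linearly at a rate that depends on the instance [1, 10]. Interior-point methods depend on $\ln(1/\varepsilon)$, but take polynomially many Newton steps in the dimensions [19].

**Accelerated Bregman methods.** Poisson inverse problems and D-optimal design are the motivating examples for relative smoothness [3, 15], and those papers leave acceleration open. Dragomir, Taylor, d'Aspremont and Bolte [11] proved that relative smoothness alone does not allow it. Hanzely, Richtárik and Xiao [13] observed accelerated convergence on these two examples, but their guarantee involves gain factors that are known only after the run. For least squares with nonnegative data, a scale-invariant $1/\sqrt\varepsilon$ bound is known through randomized coordinate descent [9]. We know of no earlier bound for (P) that has an exponent of $1/\varepsilon$ below one and a polylogarithmic prefactor.

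**Techniques we borrow.** The outer loop is accelerated dual averaging [18, 25]. Entropies weighted by a dual variable appear in work on area convexity [5, 22]. Paying for unstable rounds with a negative term, created by changing the regularizer or adding a bias, is an idea from online portfolio selection [16, 28]. Linear convergence of Frank-Wolfe with a strongly convex composite term is known under global smoothness [2, 12]. Our lower bound adapts the chain construction of [17, 20] to nonnegative matrices.

### 1.2 Main contributions and outline of the paper

(i) *Acceleration:* We compute a feasible pair with $\mathsf{Gap}\le\varepsilon$ using $O(\varepsilon^{-1/2}\ln^{9/2}(8nd/\varepsilon))$ products (Theorem 4.4).

(ii) *Adaptive metric:* The proximal metric solves an auxiliary convex problem. A Frank-Wolfe method solves this problem in polylogarithmically many steps, because its curvature along each search direction is controlled by the Frank-Wolfe gap (Proposition 4.2).

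(iii) *Optimality:* The exponent $1/2$ cannot be improved by deterministic methods, even for diagonal data (Theorem 5.1).

**Outline.** Section 2 gives the local descent lemma. Section 3 describes the algorithms and Section 4 analyzes them. Section 5 proves the lower bound, Section 6 derives applications, and Section 7 concludes. Two matrix estimates are proved in the appendices.

**Notation.** We write $\|X\|^2=\langle X,X\rangle$, so that $\|X\|_{\rm op}\le\sqrt d\,\|X\|$. For $x\ge0$, $|x|=\sum_jx_j$. Scalar functions act on vectors by coordinates and on symmetric matrices through the spectrum. We set $\operatorname{clip}(s;a,b)=\min\{b,\max\{a,s\}\}$. Computations are in exact real arithmetic, including exponentials and eigendecompositions.

## 2 Local bounds for the log-determinant

We use three standard facts [4].

- The function $\operatorname{tr}\ln$ is concave on positive definite matrices.
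- If $h$ is convex and nondecreasing, then so is $X\mapsto\operatorname{tr}h(X)$.
- Inversion reverses the semidefinite order. Hence $\phi(s):=s/(1+s)$ is operator monotone on $[0,\infty)$.

The Bregman divergence of $-\operatorname{tr}\ln$ is
$$D(X',X)=-\operatorname{tr}\ln X'+\operatorname{tr}\ln X+\langle X^{-1},X'-X\rangle\ge0 .$$
It is unchanged when the same congruence is applied to both arguments. For a threshold $\theta>0$, define
$$h(s)=\max_{0\le u\le1}\{u(s-\theta)-u^2/2\},\qquad \mathcal H_N(X)=\operatorname{tr}h(N^{-1/2}XN^{-1/2}).$$
The function $h$ vanishes up to $\theta$, is quadratic on $[\theta,1+\theta]$, and is linear afterwards. For $X\succeq0$ and $N\succ0$, the quantity $\mathcal H_N(X)$ is convex and nondecreasing in $X$. It is nonincreasing in $N$, since $N^{-1/2}XN^{-1/2}$ and $X^{1/2}N^{-1}X^{1/2}$ have the same eigenvalues. We call it the *overload* of $X$ relative to $N$.

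The self-concordant descent lemma used in [10] holds inside a Dikin ellipsoid. The next version holds for steps of any length. It separates a small entropy-like term from the overloads of the two endpoints.

**Lemma 2.1 (Descent lemma).** *Let $N\succ0$, let $z,z'\in\mathbb R^n$ have positive entries, and put $\chi_j=(z_j'-z_j)^2/(z_j+z_j')$. Then*
$$D(N+\mathcal Az',N+\mathcal Az)\le8\theta\langle N^{-1},\mathcal A\chi\rangle+32\,\mathcal H_N(\tfrac12\mathcal Az)+32\,\mathcal H_N(\tfrac12\mathcal Az').$$

*Proof.* See Appendix A. ∎

## 3 An accelerated method for log-determinant functions

### 3.1 Preliminaries

Fix $\varepsilon\in(0,1]$ and set
$$q=\lceil\ln(8n/\varepsilon)\rceil\ge3,\qquad \zeta=e^{-q},\qquad k=\lceil2^{13}\sqrt{q/\varepsilon}\,\rceil,$$
$$\theta=\frac{32}k,\qquad\beta=128k,\qquad\eta=\frac1{2^{10}q^2},\qquad\delta=\frac1{2dk^3}.$$
The constants are not optimized. We work on the box $Q=[\zeta,1]^n$ with
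$$F(x)=f(x)+|x|-1,\qquad\mathcal L(x,Y)=\operatorname{tr}\ln Y+|x|-\langle Y,\mathcal Ax\rangle .$$
The function $\mathcal L$ is affine in $x$, and
$$F(x)-\mathcal L(x,Y)=D(\mathcal Ax,Y^{-1})\ge0. \tag{3.1}$$
Progress is measured by
$$\Gamma(x,Y)=F(x)-\min_{u\in Q}\mathcal L(u,Y).$$

Our kernel is an entropy plus a large linear term:
$$\omega(s)=s\Big(1+\frac{\ln s}{2q}\Big),\qquad s\in[\zeta,1].$$
For $g\in\mathbb R$ and $\rho>0$, the minimizer of $\rho\,\omega(s)-gs$ over $[\zeta,1]$ is
$$\mathsf z(g,\rho)=\operatorname{clip}\big(e^{2qg/\rho-2q-1};\zeta,1\big).$$

**Lemma 3.1.** *For $s,s'\in[\zeta,1]$ the following hold.*

(a) $s/2\le\omega(s)\le s$.

(b) $\omega(s')-\omega(s)-\omega'(s)(s'-s)\ge\dfrac{(s'-s)^2}{4q(s+s')}$.

(c) *As a function of $\ln\rho$, the quantity $\ln\omega(\mathsf z(g,\rho))$ is nonincreasing and $4q$-Lipschitz.*

*Proof.* Part (a) follows from $-q\le\ln s\le0$, and part (b) from $\omega''(s)=1/(2qs)$. For (c), the function is continuous, and it is constant where the clip is active. Elsewhere,
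$$-\frac{d\ln\mathsf z}{d\ln\rho}=\ln\mathsf z+2q+1\in[0,2q+1],\qquad\frac{d\ln\omega}{d\ln\mathsf z}=1+\frac1{2q+\ln\mathsf z}\in[1,1+1/q].$$
The product of these two quantities is at most $4q$. ∎

### 3.2 A Frank-Wolfe method for choosing the metric

Our regularizer is $\langle W,\mathcal A\omega(z)\rangle$, where $W\succ0$ increases over time. By Lemma 3.1(a), an increase of $W$ raises the value of the proximal subproblem by an amount comparable to $\langle\Delta W,\mathcal Az\rangle$. We choose the increase so that this gain pays for the overload in Lemma 2.1. Since $z$ itself depends on $W$, the choice is implicit, and Algorithm 1 computes it. Let $\Omega(U)=\theta\operatorname{tr}U+\frac12\|U\|^2$.

> **Algorithm 1:** `FWMetric`$(N,W,g)$
>
> **Input:** $N\succ0$, $W\succeq\beta\theta N^{-1}$, $g\in\mathbb R^n$. Set $U=I$.
>
> **Repeat:**
> 1. $W^+=W+\beta N^{-1/2}UN^{-1/2}$, and $z_j=\mathsf z(g_j,\langle A_j,W^+\rangle)$ for all $j$.
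> 2. $S=N^{-1/2}(\mathcal A\omega(z))N^{-1/2}$ and $\hat U=\operatorname{clip}(S-\theta I;0,1)$.
> 3. $G=\operatorname{tr}h(S)+\Omega(U)-\langle S,U\rangle$. If $G\le\delta$, **return** $(z,W^+)$.
> 4. $U\leftarrow U+\eta(\hat U-U)$.

Write $\tilde A_j=N^{-1/2}A_jN^{-1/2}$ and $\rho_j(U)=\langle A_j,W\rangle+\beta\langle\tilde A_j,U\rangle$. Algorithm 1 is the composite Frank-Wolfe method for
$$\min_{0\preceq U\preceq I}J(U):=\Phi(U)+\Omega(U),\qquad\Phi(U)=-\frac1\beta\min_{z\in Q}\sum_j\big(\rho_j(U)\omega(z_j)-g_jz_j\big).$$
Indeed, $\Phi$ is convex, and $\nabla\Phi(U)=-S$ because the inner minimizer is unique. The matrix $\hat U$ minimizes $\Omega(\cdot)-\langle S,\cdot\rangle$ over the feasible set, with value $-\operatorname{tr}h(S)$. So $G$ is the Frank-Wolfe gap, and $G\ge J(U)-\min J$.

### 3.3 The accelerated method

Algorithm 2 runs in stages of $k$ steps. Each stage averages the old primal-dual pair with the new iterates. It also subtracts the final metric $W_k$ from the dual average, which will cancel the regularizer in the analysis.

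> **Algorithm 2:** `AccLogDet`
>
> Set $x=\frac1n\mathbf 1$ and $Y=(\mathcal Ax)^{-1}$. **Repeat $2q$ times:**
> 1. $N_0=k\mathcal Ax$, $\ W_0=2^{11}qN_0^{-1}$, $\ z_0=\zeta\mathbf 1$, $\ g_0=0$.
> 2. For $t=1,\dots,k$:
>    - $Y_t=(k+t)(N_{t-1}+\mathcal Az_{t-1})^{-1}$ and $g_t=g_{t-1}+\mathcal A^*Y_t-\mathbf 1$;
>    - $(z_t,W_t)=$ `FWMetric`$(N_{t-1},W_{t-1},g_t)$;
>    - $N_t=N_{t-1}+\mathcal Az_t$.
> 3. Replace $(x,Y)$ by
> $$x^+=\frac1{2k}\Big(kx+\sum_{t=1}^kz_t\Big),\qquad Y^+=\frac1{2k}\Big(kY+\sum_{t=1}^kY_t-W_k\Big).$$
>
> **Return** $\hat x=x/|x|$ and $\hat Y=Y/\max_j\langle A_j,Y\rangle$.

Within a stage, $N_t$ and $W_t$ are nondecreasing. Since $2^{11}q\ge2^{12}=\beta\theta$, we have $W_{t-1}\succeq\beta\theta N_{t-1}^{-1}$. Thus every call of Algorithm 1 has a valid input.

## 4 Complexity analysis

### 4.1 Complexity analysis of `FWMetric`

We bound the curvature of $\Phi$ only along the search direction, in the spirit of [10]. The following estimate compares it with the gap.

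**Lemma 4.1.** *At any iteration of Algorithm 1, let $H=\hat U-U$. Then $\|H\|^2\le2G$ and*
$$\sum_j\omega(z_j)\frac{\langle\tilde A_j,H\rangle^2}{\langle\tilde A_j,\theta I+\hat U\rangle}\le8G .$$

*Proof.* See Appendix B. ∎

**Proposition 4.2.** *Algorithm 1 stops after $O(q^2\ln(dk))$ iterations. Its output satisfies*
$$\langle W^+-W,\mathcal A\omega(z)\rangle\ge\beta\,\mathcal H_N(\tfrac12\mathcal Az)+\theta\langle W^+-W,N\rangle-\beta\delta, \tag{4.1}$$
$$0\preceq W^+-W\preceq2\beta\big(N^{-1}-(N+\mathcal Az)^{-1}\big)+\tfrac\beta kN^{-1}. \tag{4.2}$$

*Proof.* Consider one iteration. For $0\le r\le\eta$ let $U_r=U+rH$, and let $z(r)$ and $S_r$ be the values of $z$ and $S$ at $U_r$. Since $\rho_j(U_r)\ge(1-\eta)\rho_j(U)$, Lemma 3.1(c) gives
$$\omega(z_j(r))\le(1-\eta)^{-4q}\omega(z_j)\le(1+8q\eta)\,\omega(z_j). \tag{4.3}$$

*Step 1: an invariant.* We claim that every iterate satisfies
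$$\phi(S)\preceq(8q+1)(\theta I+U). \tag{4.4}$$
This holds at $U=I$ because $\phi\le1$. Suppose that it holds at $U$. We have $\theta I+\hat U\succeq\phi(S)$, since $\theta+\operatorname{clip}(s-\theta;0,1)\ge\min\{s,1\}$. Therefore
$$\theta I+U_\eta\succeq\Big(\frac{1-\eta}{8q+1}+\eta\Big)\phi(S)=\frac{1+8q\eta}{8q+1}\,\phi(S).$$
By (4.3) and operator monotonicity,
$$\phi(S_\eta)\preceq\phi((1+8q\eta)S)\preceq(1+8q\eta)\phi(S).$$
This proves (4.4) at $U_\eta$. Since $\hat U\preceq2\phi(S)$, the invariant implies
$$\theta I+\hat U\preceq(16q+3)(\theta I+U)\preceq17q(\theta I+U). \tag{4.5}$$

*Step 2: local curvature.* The input condition and (4.5) give
$$\rho_j(U_r)\ge(1-\eta)\beta\langle\tilde A_j,\theta I+U\rangle\ge\frac{(1-\eta)\beta}{17q}\langle\tilde A_j,\theta I+\hat U\rangle .$$
The derivative of $r\mapsto\Phi(U_r)$ is $-\langle S_r,H\rangle$, which is Lipschitz in $r$. By Lemma 3.1(c), (4.3) and Lemma 4.1, for almost every $r\in[0,\eta]$,
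$$\frac{d^2}{dr^2}\Phi(U_r)\le4q\beta\sum_j\frac{\omega(z_j(r))}{\rho_j(U_r)}\langle\tilde A_j,H\rangle^2\le\frac{1+8q\eta}{1-\eta}\cdot68q^2\cdot8G\le\frac G\eta .$$
Together with the convexity of $\Omega$, this yields
$$J(U_\eta)\le J(U)-\eta G+\tfrac12\eta G=J(U)-\tfrac12\eta G .$$

*Step 3: termination.* At $U=I$ we have $G\le\theta+\frac12\le1$, because $h(s)\le s$ for $s\ge0$. Since $G\ge J(U)-\min J$, after $i$ iterations
$$\tfrac12\eta G\le J(U)-\min J\le(1-\eta/2)^i .$$
So $G\le\delta$ holds after $O(\eta^{-1}\ln(1/(\eta\delta)))=O(q^2\ln(dk))$ iterations.

*Step 4: the output.* The stopping rule gives $\langle S,U\rangle\ge\operatorname{tr}h(S)+\theta\operatorname{tr}U-\delta$. Multiply by $\beta$, and use $\mathcal A\omega(z)\succeq\frac12\mathcal Az$ and $\langle W^+-W,N\rangle=\beta\operatorname{tr}U$. This proves (4.1).

By Lemma 4.1, $\|\hat U-U\|_{\rm op}\le\sqrt{2d\delta}\le1/k$. Let $Z=N^{-1/2}(\mathcal Az)N^{-1/2}$, so that $S\preceq Z$. Then
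$$U\preceq2\phi(S)+I/k\preceq2\phi(Z)+I/k .$$
Finally, $N^{-1/2}\phi(Z)N^{-1/2}=N^{-1}-(N+\mathcal Az)^{-1}$, which proves (4.2). ∎

### 4.2 Complexity analysis of `AccLogDet`

Call a pair $(x,Y)$ *admissible* if $x\in Q$ and $Y\succeq\frac18(\mathcal Ax)^{-1}$.

**Proposition 4.3.** *If a stage starts from an admissible pair $(x,Y)$, then $(x^+,Y^+)$ is admissible and*
$$\Gamma(x^+,Y^+)\le\tfrac12\Gamma(x,Y)+\frac{2^{16}q}{k^2}.$$

*Proof. Step 1: admissibility.* Clearly $x^+\in Q$. The bounds (4.2) telescope to
$$W_k\preceq(2^{11}q+3\beta)N_0^{-1}=\Big(\frac{2^{11}q}k+384\Big)(\mathcal Ax)^{-1}\preceq\frac k{16}(\mathcal Ax)^{-1}\preceq\frac k2Y,$$
where we used $k\ge2^{13}\sqrt q$. Hence
$$Y^+\succeq\frac14Y+\frac1{2k}\sum_{t=1}^kY_t .$$
We have $\mathcal Az_{t-1}\preceq N_{t-1}\preceq N_k=2k\mathcal Ax^+$; for $t=1$ the first inequality follows from $z_0\le x$. So $Y_t\succeq\frac14(\mathcal Ax^+)^{-1}$, and the new pair is admissible. Moreover, $Y^+\succeq\frac14Y$ gives
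$$(Y^+)^{-1}\preceq32\mathcal Ax=\theta N_0. \tag{4.6}$$

*Step 2: the primal sequence.* Let $x_t=(kx+\sum_{s=1}^tz_s)/(k+t)$, so that $x_0=x$, $x_k=x^+$ and $\mathcal Ax_t=N_t/(k+t)$. Put $h_0=0$ and $h_t=\mathcal H_{N_{t-1}}(\frac12\mathcal Az_t)$ for $t\ge1$. Then
$$\mathcal H_{N_{t-1}}(\tfrac12\mathcal Az_{t-1})\le h_{t-1}.$$
For $t\ge2$ this is monotonicity in $N$. For $t=1$ it holds because $\mathcal Az_0\preceq N_0/k\preceq\theta N_0$.

Let $\chi_t$ be the vector of Lemma 2.1 for the points $z_{t-1}$ and $z_t$. By (3.1) and the invariance of $D$,
$$F(x_t)=\mathcal L(x_t,Y_t)+D(N_{t-1}+\mathcal Az_t,\,N_{t-1}+\mathcal Az_{t-1}).$$
Multiply by $k+t\le2k$. Use that $\mathcal L(\cdot,Y_t)$ is an affine minorant of $F$, and apply Lemma 2.1 with $N=N_{t-1}\succeq N_0$. This gives
$$(k+t)F(x_t)\le(k+t-1)F(x_{t-1})+\mathcal L(z_t,Y_t)+512\langle N_0^{-1},\mathcal A\chi_t\rangle+\tfrac\beta2(h_{t-1}+h_t). \tag{4.7}$$

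*Step 3: the estimate functions.* Define
$$\psi_t(u)=\sum_{s=1}^t\mathcal L(u,Y_s)+\langle W_t,\mathcal A\omega(u)\rangle .$$
Up to a constant, this equals $\sum_j\big(\langle A_j,W_t\rangle\omega(u_j)-g_{t,j}u_j\big)$. So $z_t$ is its exact minimizer over $Q$. Write $\psi_t^*=\psi_t(z_t)$, and note that $\psi_0^*\ge0$.

The optimality of $z_{t-1}$, Lemma 3.1(b) and $W_{t-1}\succeq W_0$ imply
$$\psi_{t-1}(z_t)\ge\psi_{t-1}^*+\frac1{4q}\langle W_0,\mathcal A\chi_t\rangle=\psi_{t-1}^*+512\langle N_0^{-1},\mathcal A\chi_t\rangle .$$
Add $\mathcal L(z_t,Y_t)+\langle W_t-W_{t-1},\mathcal A\omega(z_t)\rangle$ to both sides. Using (4.1) and $N_{t-1}\succeq N_0$, we obtain
$$\psi_t^*\ge\psi_{t-1}^*+\mathcal L(z_t,Y_t)+512\langle N_0^{-1},\mathcal A\chi_t\rangle+\beta h_t+\theta\langle W_t-W_{t-1},N_0\rangle-\beta\delta. \tag{4.8}$$
Now sum (4.7) and (4.8) over $t$. The overloads are absorbed, because $\sum_t\frac\beta2(h_{t-1}+h_t)\le\beta\sum_th_t$. Therefore
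$$2kF(x^+)\le kF(x)+\psi_k^*-\theta\langle W_k-W_0,N_0\rangle+k\beta\delta. \tag{4.9}$$

*Step 4: the dual sequence.* Fix $u\in Q$. By the definition of $\Gamma$ and by $\omega(u)\le u$,
$$kF(x)+\psi_k^*\le k\Gamma(x,Y)+k\mathcal L(u,Y)+\sum_{t=1}^k\mathcal L(u,Y_t)+\langle W_k,\mathcal Au\rangle .$$
The terms that depend on $u$ add up to $2k(|u|-\langle Y^+,\mathcal Au\rangle)$. For the remaining terms, concavity and (4.6) give
$$k\operatorname{tr}\ln Y+\sum_t\operatorname{tr}\ln Y_t\le2k\operatorname{tr}\ln\Big(Y^++\frac{W_k}{2k}\Big)\le2k\operatorname{tr}\ln Y^++\theta\langle W_k,N_0\rangle .$$
Insert these bounds into (4.9). The term $\theta\langle W_k,N_0\rangle$ cancels, and we are left with
$$2k\big(F(x^+)-\mathcal L(u,Y^+)\big)\le k\Gamma(x,Y)+\theta\langle W_0,N_0\rangle+k\beta\delta .$$
Here $\theta\langle W_0,N_0\rangle=2^{16}q/k$ and $k\beta\delta\le64/k$. Divide by $2k$ and maximize over $u\in Q$. ∎

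**Theorem 4.4.** *For every instance and every $\varepsilon\in(0,1]$, Algorithm 2 returns $\hat x$ feasible for (P) and $\hat Y$ feasible for (D) with $\mathsf{Gap}(\hat x,\hat Y)\le\varepsilon$. It uses*
$$O\Big(\frac{\ln^{9/2}(8nd/\varepsilon)}{\sqrt\varepsilon}\Big)$$
*products. Each product is accompanied by $O(n)$ scalar operations and $O(1)$ multiplications, inversions and eigendecompositions of $d\times d$ matrices.*

*Proof.* The initial pair is admissible. It satisfies $F(x)=\operatorname{tr}\ln Y$ and $\langle Y,\mathcal Au\rangle\le\langle Y,\mathcal A\mathbf 1\rangle=n$ for all $u\in Q$. So initially $\Gamma\le n$. By Proposition 4.3, the final pair satisfies
$$\Gamma(x,Y)\le4^{-q}n+\frac{2^{17}q}{k^2}\le\frac\varepsilon8+\frac\varepsilon{512}.$$

Let $\gamma=\max_j\langle A_j,Y\rangle$. Let $u\in Q$ equal $1$ at a maximizing index and $\zeta$ elsewhere. Then
$$\mathcal L(u,Y)\le\operatorname{tr}\ln Y+1-\gamma+n\zeta\le\operatorname{tr}\ln\hat Y+\varepsilon/8 .$$
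Also $f(\hat x)=f(x)+\ln|x|\le F(x)$. Hence $\mathsf{Gap}(\hat x,\hat Y)\le\Gamma(x,Y)+\varepsilon/8\le\varepsilon$.

There are $2qk$ calls of Algorithm 1. By Proposition 4.2, each uses $O(q^2\ln(dk))$ products. Since $k=O(\sqrt{q/\varepsilon})$, the bound follows. ∎

## 5 A matching lower bound

Suppose that the $A_j$ are diagonal, with diagonals given by the columns of a nonnegative matrix $A\in\mathbb R^{d\times n}$. Then $f(x)=-\frac1d\sum_i\ln(Ax)_i$, and products are multiplications by $A$ and $A^\top$. In one *round*, a method chooses arbitrary real vectors $v,w$ and receives $Av$ and $A^\top w$.

**Theorem 5.1.** *Let $K\ge2$ and $n=d=2K(K+1)$. For every deterministic method that outputs $x\in\Delta_n$ after $K-1$ rounds, there is a nonnegative matrix $A$ with*
$$f(x)-\min_{\Delta_n}f\ge2^{-11}K^{-2}.$$

*Proof.* Split the rows into blocks $R_1,\dots,R_K$ and the columns into blocks $C_1,\dots,C_K$, each of size $2K+2$. Given vectors $s\in[-1,1]^d$ and $\sigma\in[-1,1]^n$, define linear forms in $v\in\mathbb R^n$ by
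$$\mu_\ell=K\sum_{j\in C_\ell}v_j,\qquad\xi_\ell=K\sum_{j\in C_\ell}\sigma_jv_j,\qquad b_\ell=\frac{\mu_{\ell-1}+\mu_\ell}2,\qquad c_\ell=\frac{\xi_\ell-\xi_{\ell-1}}4,$$
for $1\le\ell\le K$, with $\mu_0=\mu_K$ and $\xi_0=b_1$. Define $A$ by
$$(Av)_i=b_\ell+s_ic_\ell\qquad(i\in R_\ell).$$
For $v\ge0$ we have $|c_\ell|\le\frac34b_\ell$. So $A$ is nonnegative, with no zero row or column.

We choose $s$ and $\sigma$ one block per round, treating the output as a last query $(v_K,w_K)=(x,0)$. On receiving $(v_r,w_r)$, we make two choices.

- We choose $\sigma$ on $C_r$ orthogonal to the restrictions of $v_1,\dots,v_r$, and scaled so that its largest absolute entry equals $+1$.
- We choose $s$ on $R_r$ as an extreme point of the set of vectors in the cube that are orthogonal to $\mathbf 1$ and to the restrictions of $w_1,\dots,w_r$. There are at most $K+1$ linear constraints, so at least half of its entries are $\pm1$.

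Blocks chosen later are also orthogonal to $v_r$ and $w_r$. Hence $Av_r$ and $A^\top w_r$ depend only on the blocks already chosen, and all answers agree with the final matrix.

Put mass $1/K$ on one index with $\sigma_j=1$ in each column block. This point has $b_\ell=1$ and $c_\ell=0$ for all $\ell$, so $\min f\le0$.

Now evaluate the forms at the output $x$. We may assume that all $b_\ell>0$, since otherwise $f(x)=\infty$. We have $\sum_\ell b_\ell=K$ and $\xi_K=0$, so $\sum_\ell c_\ell=-b_1/4$. On each block, $s$ has mean zero and mean square at least $1/2$. The inequality $\ln(1+u)\le u-u^2/4$ for $-1<u\le1$ gives
$$f(x)\ge\frac1K\sum_{\ell=1}^K\Big(b_\ell-1-\ln b_\ell+\frac{c_\ell^2}{8b_\ell^2}\Big).$$
If some $b_\ell\notin[\frac12,2]$, the right side is at least $1/(6K)$. Otherwise $\sum_\ell c_\ell^2\ge1/(64K)$ by Cauchy-Schwarz, and the right side is at least $2^{-11}K^{-2}$. ∎

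Thus $\Omega(\varepsilon^{-1/2})$ products are necessary already for $n,d=O(1/\varepsilon)$.

## 6 Applications

### 6.1 Portfolios, Poisson likelihood and proportional fairness

Let $A\in\mathbb R_+^{m\times n}$ have no zero row or column, and let $\operatorname{nnz}(A)$ be its number of nonzero entries. Let $d_1,\dots,d_m$ be positive integers with sum $d$, and put $p_i=d_i/d$. Take $A_j$ diagonal, with the entry $A_{ij}$ repeated $d_i$ times. Every matrix in Algorithm 2 then has the same diagonal pattern and can be stored as a vector of length $m$.

**Corollary 6.1.** *The problems*
$$\max_{x\in\Delta_n}\sum_ip_i\ln(Ax)_i\qquad\text{and}\qquad\max_{y>0}\Big\{\sum_ip_i\ln y_i:\ \sum_ip_iA_{ij}y_i\le1\text{ for all }j\Big\}$$
*can be solved to additive error $\varepsilon$ with $O\big(\operatorname{nnz}(A)\,\varepsilon^{-1/2}\ln^{9/2}(8nd/\varepsilon)\big)$ operations.*

The first problem is the log-optimal portfolio problem. It also covers maximum likelihood for mixture weights and, after rescaling the columns, Poisson likelihood with counts $d_i$. The second problem is proportional fairness under packing constraints. The corresponding earlier bounds are $\tilde O(\operatorname{nnz}(A)/\varepsilon)$ [8, 26].

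### 6.2 D-optimal design and enclosing ellipsoids

Let $a_1,\dots,a_n$ be nonzero vectors spanning $\mathbb R^d$, and take $A_j=a_ja_j^\top$. A product costs $O(nd^2)$ operations. The ellipsoid $\{v:v^\top\hat Yv\le d\}$ contains all the points $\pm a_j$, and its volume is proportional to $(\det\hat Y)^{-1/2}$.

**Corollary 6.2.** *With $\tilde O(nd^2/\sqrt\varepsilon)$ operations one can compute a design of D-efficiency at least $e^{-\varepsilon}$, and an ellipsoid containing $\pm a_1,\dots,\pm a_n$ whose volume is at most $e^{d\varepsilon/2}$ times the minimum.*

In particular, for $\gamma\in(0,1]$, a volume factor $1+\gamma$ takes $\tilde O(\sqrt{d/\gamma})$ products, compared with $\tilde O(d/\gamma)$ from [6].

**Remark 6.3.** The methods of [6, 14] also guarantee $\max_j\langle A_j,(\mathcal Ax)^{-1}\rangle\le1+\varepsilon$. This is stronger than a gap of $\varepsilon$, and we do not improve the complexity of that criterion. We also make no comparison with sketching techniques that lower the cost of a single pass.

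## 7 Conclusion

In high dimension, the deterministic complexity of (P) is $\varepsilon^{-1/2}$ products up to logarithmic factors, regardless of the conditioning of the data. Example 1.1 shows that the usual acceleration inequality fails for every fixed kernel. We avoid this obstruction by enlarging the metric where the local Hessian norm shows an overload, and by subtracting the accumulated metric from the dual iterate.

Our constants and logarithmic factors are large, and we make no claim about practical speed. It remains open whether the inner loop can be removed, whether the criterion of Remark 6.3 can be accelerated, and whether the method extends from the simplex to density matrices.

## Appendix A: Proof of Lemma 2.1

By congruence invariance we may assume $N=I$. Put $\Sigma=\mathcal A(z+z')\succ0$ and $H=\mathcal A(z'-z)$. Work in an eigenbasis of $\Sigma$, with eigenvalues $\sigma_a$.

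Let $R=\Sigma^{-1/2}H\Sigma^{-1/2}$. Since $-\Sigma\preceq H\preceq\Sigma$, we have $\sum_bR_{ab}^2\le1$ for every $a$. The block matrix
$$\begin{pmatrix}\Sigma&H\\H&\mathcal A\chi\end{pmatrix}=\sum_j\begin{pmatrix}z_j+z_j'&z_j'-z_j\\z_j'-z_j&\chi_j\end{pmatrix}\otimes A_j$$
is positive semidefinite. Its Schur complement gives $H\Sigma^{-1}H\preceq\mathcal A\chi$, and so
$$\frac1d\sum_{a,b}\sigma_aR_{ab}^2=\operatorname{tr}(H\Sigma^{-1}H)\le\operatorname{tr}\mathcal A\chi. \tag{A.1}$$

For $r\in[0,1]$, let $X_r=I+(1-r)\mathcal Az+r\mathcal Az'$ and $m(r)=\min\{r,1-r\}$. Then $X_r\succeq I+m(r)\Sigma$. Taylor's formula expresses the divergence through the local Hessian norm:
$$D(X_1,X_0)=\int_0^1(1-r)\operatorname{tr}(X_r^{-1}HX_r^{-1}H)\,dr .$$
The expression $\operatorname{tr}(PHP'H)$ is nondecreasing in each of $P,P'\succeq0$. With $\lambda_a=\sigma_a/(1+m(r)\sigma_a)$, it follows that
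$$\operatorname{tr}(X_r^{-1}HX_r^{-1}H)\le\frac1d\sum_{a,b}\lambda_a\lambda_bR_{ab}^2 .$$

If $\min\{\sigma_a,\sigma_b\}\le8\theta$, we use $\lambda_a\lambda_b\le8\theta(\sigma_a+\sigma_b)$. Otherwise we use $\lambda_a\lambda_b\le\frac12(\lambda_a^2+\lambda_b^2)$. By (A.1) and $\sum_bR_{ab}^2\le1$,
$$\operatorname{tr}(X_r^{-1}HX_r^{-1}H)\le16\theta\operatorname{tr}\mathcal A\chi+\frac1d\sum_{a:\,\sigma_a>8\theta}\lambda_a^2 .$$
By the symmetry $r\leftrightarrow1-r$,
$$\int_0^1(1-r)\lambda_a^2\,dr=\int_0^{1/2}\frac{\sigma_a^2\,dr}{(1+r\sigma_a)^2}=\frac{\sigma_a^2}{2+\sigma_a}.$$

For $u\ge0$ we have $h(\theta+u)\ge u^2/(2+2u)$. So for $\sigma>8\theta$,
$$h(\sigma/4)\ge h(\theta+\sigma/8)\ge\frac{\sigma^2}{64(2+\sigma)}.$$
Consequently,
$$D(X_1,X_0)\le8\theta\operatorname{tr}\mathcal A\chi+64\operatorname{tr}h(\Sigma/4).$$
The matrix $\Sigma/4$ is the average of $\frac12\mathcal Az$ and $\frac12\mathcal Az'$. Convexity of $\operatorname{tr}h$ completes the proof. ∎

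## Appendix B: Proof of Lemma 4.1

Work in an eigenbasis of $S$, with eigenvalues $s_1\ge\dots\ge s_d$. The matrix $V=\theta I+\hat U$ is diagonal, with entries $v_a=\operatorname{clip}(s_a;\theta,1+\theta)$. Put $e_a=(s_a-1-\theta)_+$.

Since $\operatorname{tr}h(S)=\langle S,\hat U\rangle-\Omega(\hat U)$, expanding the square gives
$$G=\langle S-V,H\rangle+\tfrac12\|H\|^2 .$$
If $s_a<\theta$, then $s_a-v_a<0$ and $H_{aa}=-U_{aa}\le0$. If $s_a\ge\theta$, then $s_a-v_a=e_a$. Therefore
$$G\ge\frac1d\sum_ae_aH_{aa}+\tfrac12\|H\|^2. \tag{B.1}$$

Let $P=\{a:e_a>0\}$. The principal submatrix $H_{PP}=I-U_{PP}$ lies between $0$ and $I$, so $H_{PP}^2\preceq H_{PP}$. Hence
$$0\le\sum_{a\in P}H_{ab}^2\le H_{bb}\qquad(b\in P). \tag{B.2}$$
In particular, (B.1) implies $\|H\|^2\le2G$.

Write $H=T+T^\top$ with $T$ upper triangular, so that $|T_{ab}|\le|H_{ab}|$. Apply Cauchy-Schwarz to the matrices $V^{1/2}\tilde A_j^{1/2}$ and $V^{-1/2}T\tilde A_j^{1/2}$:
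$$\langle\tilde A_j,H\rangle^2=4\big(\operatorname{tr}(\tilde A_jT)\big)^2\le4\langle\tilde A_j,V\rangle\,\langle\tilde A_j,T^\top V^{-1}T\rangle .$$
Since $\sum_j\omega(z_j)\tilde A_j=S$, the sum in the lemma is at most
$$4\langle S,T^\top V^{-1}T\rangle\le\frac4d\sum_{a\le b}H_{ab}^2\frac{s_b}{v_a}.$$

For $a\le b$ we have $v_a\ge v_b$ and $s_b\le v_b+e_b$. If $e_b>0$, then also $a\in P$ and $v_a\ge1$. Thus $s_b/v_a\le1+e_b$. By (B.2) and (B.1), the sum is at most
$$4\|H\|^2+\frac4d\sum_be_bH_{bb}\le8G .\qquad∎$$
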